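\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bR{{\mathbb R}}
\newcommand\bE{{\mathbb E}}
\newcommand\bG{{\mathbb G}}
\newcommand\CV{{\mathcal V}}
\newcommand\CW{{\mathcal W}}
\newcommand\CN{{\mathcal N}}
\newcommand\CI{{\mathcal I}}
\newcommand\CO{{\mathcal O}}
\newcommand\bu{{\mathbf u}}
\newcommand\by{{\mathbf y}}
\newcommand\one{{\mathbf 1}}
\newcommand\sfa{{\mathsf a}}
\newcommand\sfb{{\mathsf b}}
\newcommand\sfA{{\mathsf A}}
\newcommand\sfB{{\mathsf B}}
\newcommand\ep{\varepsilon}
\newcommand\tO{\widetilde O}
\newcommand\tr{\operatorname{tr}}
\newcommand\In{\operatorname{In}}
\newcommand\ip[2]{\langle #1,#2\rangle}

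\begin{document}

\title[Ramanujan bigraphs of all valencies]{Ramanujan bigraphs and Ramanujan coverings of all valencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ramanujan bigraphs, in the two-sided sense of Hashimoto, exist for every pair of valencies. They can be found in every sufficiently large admissible size, with logarithmic girth. We also prove that every finite connected biregular bigraph, and every finite connected regular graph, has a two-sided Ramanujan covering of every sufficiently large degree. As a consequence, every torsion-free co-compact lattice in the $p$-adic group $SU(3)$ has subgroups of all large indices whose new Iwahori-spherical spectrum is tempered.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of Ramanujan bigraphs with prescribed valencies. Let $X$ be a finite connected bipartite graph with $n_1$ vertices of valency $q_1+1$ on one side and $n_2$ vertices of valency $q_2+1$ on the other. We assume throughout that $q_1\ge q_2\ge1$, and that $q_1\ge2$, which only excludes the cycles. Let $\lambda_1>\lambda_2\ge\dots\ge\lambda_{n_1}$ be the singular values of the $n_1\times n_2$ biadjacency matrix. Following Hashimoto \cite{H}, $X$ is a \emph{Ramanujan bigraph} if
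\begin{equation}\label{ram}
\sqrt{q_1}-\sqrt{q_2}\le\lambda\le\sqrt{q_1}+\sqrt{q_2}
\end{equation}
for $\lambda=\lambda_2,\dots,\lambda_{n_1}$. The zeta function of such a graph satisfies the Riemann Hypothesis.

In the spirit of \cite{LPS}, Ballantine and Ciubotaru \cite{BC} used automorphic forms on inner forms of $SU(3)$ to obtain infinite families of Ramanujan bigraphs with $(q_1,q_2)=(q^3,q)$, where $q$ is a prime power. Explicit families were given in \cite{BFG} and by Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}, who ask for which $(q_1,q_2)$ infinite families exist. Marcus, Spielman and Srivastava \cite{MSS} achieve the upper bound in (\ref{ram}) for all valencies, and this settles the case $q_1=q_2$. The case $q_2=1$ is equivalent, by subdividing edges, to the existence of non-bipartite regular Ramanujan graphs, proved by Huang, McKenzie and Yau \cite{HMY}. Random bigraphs and random coverings have their nontrivial spectrum within $o(1)$ of that of the covering tree \cite{BDH,BoC}. For $q_1>q_2\ge2$, however, no pair other than $(q^3,q)$ appears to have been known. Our first result answers the question completely. Here $c>0$ is an absolute constant.

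\begin{theorem}\label{t:exist}
For every sufficiently large $n$ divisible by $q_1+1$ and $q_2+1$, there is a simple connected Ramanujan bigraph with valencies $(q_1+1,q_2+1)$, with $n$ edges, and with girth at least $c\log_{q_1+1}n$.
\end{theorem}

The families of \cite{BC} come from finite index subgroups of a lattice, that is, from coverings. Our second result produces coverings of an arbitrary base. The \emph{new} singular values, or eigenvalues, of a covering are those that remain when the ones of the base are removed, with multiplicity.

\begin{theorem}\label{t:cover}
Let $X_0$ be a finite connected bigraph with valencies $(q_1+1,q_2+1)$, possibly with multiple edges. For every sufficiently large $n$, there is a connected $n$-fold covering of $X_0$, with girth at least $c\log_{q_1+1}n$, all of whose new singular values satisfy (\ref{ram}).
\end{theorem}

Coverings that satisfy the upper bound alone exist in every degree, by Hall, Puder and Sawin \cite{HPS}. For $q_2=1$, Theorem \ref{t:cover} says that every connected $d$-regular graph, $d\ge3$, has coverings of all large degrees with new eigenvalues in $[-2\sqrt{d-1},2\sqrt{d-1}]$. The same assertion for coverings of degree two is the conjecture of Bilu and Linial \cite{BL}, which is false \cite{X,Be}. Xu \cite[\S8]{X} asked whether some degree always works, and so the answer is yes. The application to $SU(3)$ is Corollary \ref{c:su3}. Our graphs are not explicit, and we do not estimate how large $n$ has to be.

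The plan of the proof is that of the recent preprint \cite{OAI}, which constructs regular non-bipartite Ramanujan graphs. One glues half-edges a pair at a time until the spectral bound holds with an error slightly larger than $n^{-2/3}$, and then removes the error by biased switchings. In the regular case, the operator (\ref{HS}) and its rank two update, the use of auxiliary nearby spectral parameters, the exclusion of short cycles, and the analysis of the switchings by a Schur complement all appear in \cite{OAI}. Replacing missing edges by infinite trees goes back at least to \cite{BHY}.

Three points are different here. First, the lower bound in (\ref{ram}) is the edge of an interior gap of the spectrum, so we work with the inertia of indefinite operators instead of positivity. Second, we do not compare the resolvent entry by entry with sums over paths. A few traces and mean square bounds are enough, which makes the proof short. Third, in a covering one may only switch edges that lie over the same edge of the base. This requires the extreme eigenfunctions to be equidistributed over the base, which we obtain by a counting argument (Proposition \ref{p:equi}). No result of \cite{OAI} or \cite{HMY} is used.

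In \S2, we put the two theorems in a common setting and fix notation. In \S3, we analyze the gluing process. In \S4, we carry out the switchings and deduce the results stated above.

\section{Preliminaries}

\subsection{}\label{s:setup}
Fix a vertex set $V=V_1\sqcup V_2$ and attach $q_\nu+1$ half-edges to every vertex of $V_\nu$, $\nu=1,2$. Let $\Omega$ be the set of half-edges. We partition $V$ into \emph{fibers}, and $\Omega$ into $2h$ \emph{types} with $n$ elements each. The types come in $h$ pairs $\{i,\bar i\}$, called \emph{colors}, with $i$ and $\bar i$ on opposite sides. There are two cases, one for each theorem.
\begin{enumerate}
\item[(I)] $|V_\nu|=n/(q_\nu+1)$, the fibers are $V_1$ and $V_2$, and $h=1$.
\item[(II)] $V=V(X_0)\times\{1,\dots,n\}$. The fibers, types and colors correspond to the vertices, half-edges and edges of $X_0$.
\end{enumerate}
A \emph{gluing} is an involution $M$ of $\Omega$ which maps every type $i$ to $\bar i$. It defines a bigraph $X$, which in case (II) covers $X_0$. There are $(n!)^h$ gluings.

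Let $N:\bR^V\to\bR^\Omega$ be the pull-back of functions. Viewing $M$ as a permutation matrix, the adjacency matrix of $X$ is $A=N^TMN$. Let $\CV\subset\bR^\Omega$ consist of the functions with sum zero on every type, and let $\CW=\CW_1\oplus\CW_2\subset\bR^V$ consist of the functions with sum zero on every fiber. The maps $N$ and $N^T$ intertwine the orthogonal projections onto $\CW$ and $\CV$. From now on $A$ acts on $\CW$. The numbers $\lambda$ for which we need (\ref{ram}) are the $\dim\CW_1$ singular values of $A:\CW_1\to\CW_2$.

In two situations, the lower bound in (\ref{ram}) needs no attention. One is $q_1=q_2$. The other, which we call \emph{exceptional}, is case (II) when $q_2=1$ and $X_0$ is the subdivision of a bipartite regular graph. There the numbers $\lambda^2-q_1-1$ are the new eigenvalues of a covering of a bipartite graph. They are symmetric about $0$, so the upper bound implies the lower one. In these two situations a \emph{sign} means $\sigma=+1$; otherwise it means $\sigma=\pm1$. Set
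$$z_\sigma=\sqrt{q_1}+\sigma\sqrt{q_2}>0.$$

A symmetric operator on $\CW$ has the \emph{correct inertia} for $\sigma=+1$ if it is positive definite. It has the correct inertia for $\sigma=-1$ if it is invertible with exactly $\dim\CW_1$ negative eigenvalues. For $z>0$, the operator $z-A$ has the correct inertia if and only if $\sigma(z-\lambda)>0$ for all the singular values $\lambda$ above. Thus we look for a gluing such that $z_\sigma-A$ has the correct inertia for every sign.

\subsection{}
Set $t_\sigma=\sigma(q_1q_2)^{-1/2}$ and $\bar\nu=3-\nu$. For $t$ near $t_\sigma$, define
$$z=\sqrt{\frac{(1+q_1t)(1+q_2t)}{t}},\qquad \zeta_\nu=\frac{1+q_{\bar\nu}t}{z},\qquad g_\nu=\frac{\zeta_{\bar\nu}}{1-t},$$
and define $\chi_\nu>0$ by $q_\nu\chi_\nu^4\zeta_{\bar\nu}^2=t/t_\sigma$. Then
\begin{equation}\label{tree}
\zeta_1\zeta_2=t,\quad\chi_1\chi_2=1,\quad z-q_\nu\zeta_\nu=\frac1{\zeta_{\bar\nu}},\quad z-(q_\nu+1)\zeta_\nu=\frac1{g_\nu}.
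\end{equation}
Since $z^2=q_1+q_2+t^{-1}+q_1q_2t$, the function $z$ decreases in $t$ when $t/t_\sigma<1$, and $\sigma(z-z_\sigma)$ is asymptotic to a positive multiple of $(t-t_\sigma)^2$. At $t=t_\sigma$ we have
\begin{equation}\label{crit}
\begin{gathered}
z=z_\sigma,\quad\zeta_1=q_1^{-1/2},\quad\zeta_2=\sigma q_2^{-1/2},\quad\chi_\nu^4=q_{\bar\nu}/q_\nu,\\
\frac{d\zeta_\nu}{dt}=\frac{q_{\bar\nu}}z,\qquad\frac{dg_\nu}{dt}=\frac{q_{\bar\nu}g_\nu^2}z+\frac{q_\nu}{z(1-t)^2}.
\end{gathered}
\end{equation}
We write $\zeta,\bar\zeta,g,\chi$ for the operators that multiply a function by $\zeta_\nu,\zeta_{\bar\nu},g_\nu,\chi_\nu$ on the side $\nu$. Finally, set
$$J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\bG(t)=\frac1{1-t}\begin{pmatrix}\zeta_2&t\\t&\zeta_1\end{pmatrix}.$$
The second matrix is the resolvent of the biregular tree at $z$, restricted to the two ends of an edge.

\subsection{}
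The integer $n$ is always large. We use the scales
\begin{gather*}
B=n^{1/1000},\quad\ep=n^{-1/3}B,\quad\eta=\ep^2,\quad\xi=B^{-1/5},\quad\ell_*=\lceil n^{2/3}\rceil,\\
p=10^4,\quad\Lambda=n^{1/p}\ep^{-1},\quad L=n^\gamma,\quad\kappa=(L\Lambda)^{-1},\quad g_0=\lfloor\log_{q_1+1}L\rfloor.
\end{gather*}
Note that $n\ep^3=B^3$ and $\Lambda^2=n^{2/3}B^{-9/5}$. The constants in $O(\cdot)$, $\lesssim$, $\asymp$ may depend on $q_1,q_2,X_0$. The symbol $\tO(x)$ means $O(L^Cx)$ with an absolute exponent $C$. Finitely many such exponents occur, none depending on $\gamma$, and we fix $\gamma>0$ so small that $L^{C+1}\le B^{1/100}$ for all of them.

We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, and $e_x$ for a standard basis vector. An event is \emph{likely} if its probability tends to $1$ as $n\to\infty$.

\subsection{}
Let $\In$ denote inertia. If $H$ and $C$ are invertible and symmetric, and $Y=C^{-1}-E^TH^{-1}E$, then Schur complements give
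\begin{equation}\label{wood}
\begin{gathered}
\In(H-ECE^T)+\In(C)=\In(H)+\In(Y),\\
(H-ECE^T)^{-1}=H^{-1}+H^{-1}EY^{-1}E^TH^{-1}\quad\text{if $Y$ is invertible}.
\end{gathered}
\end{equation}

Edges are written $xy$ with $x\in V_1$, $y\in V_2$. To \emph{switch} two edges $xy$, $x'y'$ of the same color is to replace them by $xy'$, $x'y$. The following observation is in the spirit of \cite{ES}.

\begin{lemma}\label{l:girth}
Assume that $X$ has girth at least $k\ge1$. Switch some pairs of edges, where all the edges involved are at mutual distance at least $k$. Then every cycle through a new edge has length greater than $k$.
\end{lemma}

\begin{proof}
The new edges are disjoint, so the cycle contains a path of old edges joining two distinct endpoints of removed edges. If these lie on different removed edges, the path has length at least $k$. If they lie on the same one, the path has length at least $k-1$ and the cycle uses two new edges.
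\end{proof}

\section{The gluing process}

\subsection{}
Consider a partial gluing which leaves $\ell_i+1$ half-edges of type $i$ \emph{free}, where $\ell_i=\ell_{\bar i}\ge2$. Its \emph{stage} is $\ell=\frac12\sum_i\ell_i$. Let $U\subset\CV$ be the subspace of functions supported on the free half-edges. Let $P=\sum_iP_i$ be the projection onto $U$, split according to types, so that $P_i$ has rank $\ell_i$. Every completion $M$ preserves $U$, and $M(I-P)$ does not depend on the completion. Define
\begin{equation}\label{HS}
H(t)=z-N^T\big(M(I-P)+\zeta P\big)N\quad\text{on }\CW.
\end{equation}
For a complete gluing, $P=0$ and $H(t)=z-A$. When $H(t)$ is invertible, set
$$\Gamma=PNH^{-1}N^TP,\qquad S=\chi\big((1-t)\Gamma-\bar\zeta\big)\chi\quad\text{on }U.$$

For a free half-edge $a$, let $u_a=Pe_a/\|Pe_a\|$. If $a$ is uniform among the free half-edges of type $i$, then
\begin{equation}\label{iso}
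\bE\,u_a=0,\qquad\bE\,u_au_a^T=P_i/\ell_i.
\end{equation}
We will follow the quantities
\begin{gather*}
d_a=\ip{u_a}{Su_a},\qquad r_a=\|Su_a\|^2,\qquad D=\sum_ad_a^2,\\
\tau_i=\tr(P_iS),\qquad Q_i=\tr(P_iS^2),\qquad\Phi=\tr S^{2p}.
\end{gather*}
The averages of $d_a$ and $r_a$ over type $i$ are $\tau_i/\ell_i$ and $Q_i/\ell_i$. Let $\rho$ be the largest of the averages of $r_a^2$ over a type.

For the empty gluing, $H(t)=g^{-1}$ by (\ref{tree}), and this has the correct inertia by (\ref{crit}). In that case $S$ is the restriction to $\CV$ of $S_0=\chi^2\bar\zeta(NN^T-I)$. This matrix has bounded norm, zero diagonal, and rows of squared length $t/t_\sigma$. Hence, initially,
\begin{equation}\label{init}
D=O(1/n),\qquad\tau_i=O(1),\qquad Q_i\le nt/t_\sigma.
\end{equation}

A \emph{step} glues two free half-edges $a_1,a_2$ of the same color, on the sides $1$ and $2$. When discussing a step, we call their types $1$ and $2$, we abbreviate $u_{a_i},d_{a_i},r_{a_i}$ to $u_i,d_i,r_i$, and we mark with a prime the objects after the step. Let $\bu$ be the matrix with columns $u_1,u_2$, so that $P'=P-\bu\bu^T$. Set
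$$Z=\bu^TS\bu=\begin{pmatrix}d_1&b\\b&d_2\end{pmatrix},\qquad\omega=|b|+|d_1d_2|,\qquad\by=P'S\bu=S\bu-\bu Z.$$
If $\omega\le1/10$, then $\det(J-Z)<0$, and $W=(J-Z)^{-1}$ satisfies
\begin{gather}
W_{12}=1+O(\omega),\qquad W_{ii}=d_{\bar i}\,(1+O(\omega)),\label{W}\\
ZW=J(W-J),\qquad I+WZ=WJ,\qquad(ZWZ)_{ii}=W_{\bar i\bar i}-d_i.\label{W2}
\end{gather}
The \emph{transport} of a vector $s\in U$ is
$$s'=P's+\by W\alpha\in U',\qquad\text{where }\alpha=\bu^Ts.$$

\begin{lemma}\label{l:update}
Assume that $H$ has the correct inertia.
\begin{enumerate}
\item If $\omega\le1/10$, then $H'$ has the correct inertia and $S'=P'SP'+\by W\by^T$. In particular, for $f\in U'$, the vector $S'f$ is the transport of $Sf$. If $M$ completes the new partial gluing and $M-S'$ is invertible on $U'$, then $M-S$ is invertible on $U$, and
\begin{equation}\label{gauss}
\ip s{(M-S)^{-1}s}=\alpha^TW\alpha+\ip{s'}{(M-S')^{-1}s'}.
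\end{equation}
\item If $\|S\|<1$, then $z-A$ has the correct inertia for every completion.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $M\bu=\bu J$, so $H'=H-N^T\bu(J-\zeta)\bu^TN$, where $\zeta$ is now a diagonal $2\times2$ matrix. Also
$$(J-\zeta)^{-1}=\frac{J+\bar\zeta}{1-t},\qquad(J-\zeta)^{-1}-\bu^T\Gamma\bu=\frac{\chi^{-1}(J-Z)\chi^{-1}}{1-t}.$$
Both matrices have negative determinant, so (\ref{wood}) gives the inertia of $H'$ and the formula for $S'$. This formula says that $M-S'$ is the Schur complement of the block $J-Z$ in $M-S$, whence (\ref{gauss}). For (2), make the same computation with $U$ and $M|_U$ in place of the span of $\bu$ and $J$. Both $M-\zeta$ and $M-S$ are invertible on $U$ with signature zero.
\end{proof}

\subsection{}
A \emph{parameter} of sign $\sigma$ is a number $t$ with $0<1-t/t_\sigma=O(\ep)$. Comparing two parameters bounds the rows of $S$ in terms of its diagonal. The constant $1$ in (2) below is essential.

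\begin{lemma}\label{l:comp}
Let $\hat t<t$ be parameters of the same sign such that $H(t)$ and $H(\hat t)$ have the correct inertia.
\begin{enumerate}
\item $\Gamma(t)\succeq-O(1)/(t-\hat t)$ and $\Gamma(\hat t)\preceq O(1)/(t-\hat t)$.
\item Assume that $t-\hat t=\kappa$ and that $\|S\|\le\Lambda$ at both parameters. Then, at both parameters and for every free $a$,
$$r_a\le1+O(1/L)+O(\kappa^{-1})\big(|d_a(t)|+|d_a(\hat t)|\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\zeta(t)-\zeta(\hat t)$. By (\ref{crit}), on the side $\nu$ it equals $(t-\hat t)(q_{\bar\nu}/z_\sigma+O(\ep))>0$. Since $z(\hat t)\ge z(t)$, we have $H(\hat t)-H(t)\succeq N^TP\Delta PN$.

The two ends of the order interval from $H(t)$ to $H(\hat t)$ are invertible with the same inertia. By monotonicity of eigenvalues, every operator in the interval is invertible. Differentiating along segments, we see that inversion reverses the order on it. For $0\le x\le1$, the interval contains $H(t)+xN^TP\Delta PN$ and $H(\hat t)-xN^TP\Delta PN$. Their invertibility for all such $x$ forces $\Delta^{-1}+\Gamma(t)\succ0$ and $\Delta^{-1}-\Gamma(\hat t)\succ0$, which is (1).

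Taking $x=1$ and using (\ref{wood}), we find that $\Gamma(t)-\Gamma(\hat t)$ dominates both
$$\Gamma(t)\big(\Delta^{-1}+\Gamma(t)\big)^{-1}\Gamma(t)\quad\text{and}\quad\Gamma(\hat t)\big(\Delta^{-1}-\Gamma(\hat t)\big)^{-1}\Gamma(\hat t).$$
In (2) we have $\kappa\|\Gamma\|=O(1/L)$. Thus $\Gamma(t)-\Gamma(\hat t)\succeq(1-O(1/L))\Gamma\Delta\Gamma$, with $\Gamma$ taken at either parameter. Now substitute $\Gamma=g+(1-t)^{-1}\chi^{-1}S\chi^{-1}$, evaluate at $u_a$ with $a$ on the side $\nu$, and divide by $\kappa$. Since $q_{\bar\mu}\chi_\mu^{-2}\chi_\nu^{-2}=q_\nu+O(\ep)$ for $\mu=1,2$, we get
$$\frac{dg_\nu}{dt}+O\Big(\ep+\frac{|d_a(t)|+|d_a(\hat t)|}\kappa\Big)\ge(1-O(1/L))\Big(\frac{q_{\bar\nu}g_\nu^2}z+\frac{q_\nu\,r_a}{z(1-t)^2}\Big),$$
with the coefficients evaluated at $t_\sigma$. The last formula in (\ref{crit}) gives (2).
\end{proof}

\subsection{}\label{s:step}
We now take one random step. In this subsection, a bounded set of parameters is called \emph{active}. We assume that
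\begin{equation}\label{bal}
\ell\ge1/\xi,\qquad|\ell_i-\ell/h|\le\sqrt\ell\log n\quad\text{for all }i,
\end{equation}
and that, for every active parameter, $H$ has the correct inertia and
\begin{equation}\label{reg}
D\le L^2,\quad\rho\le1+O(1/L),\quad\|S\|^2\le\xi\ell/8,\quad\sum_{r_a>2}r_a^2\le\xi\ell.
\end{equation}
Then $\|S\|_2^2\lesssim\ell$. Let $r_*$ be the maximum of $1+r_a$ over all free $a$ and all active parameters. We have $r_*^2\lesssim\xi\ell$, and hence $r_*/\ell\lesssim\xi$.

A pair $(a_1,a_2)$ is \emph{admissible} if $\omega\le1/10$ for all active parameters, and if its two vertices are at distance at least $g_0$ in the graph glued so far. The random step chooses the color $\{i,\bar i\}$ with probability $\ell_i/\ell$, and then glues a uniform admissible pair of this color. We write $\bE^*$ for the expectation over this step.

In the proofs, $\bE$ refers to a fixed color and to independent uniform $a_1,a_2$, and $\one$ is the indicator of admissibility. Expressions involving $W$ are used only on admissible pairs. We have $\bE d_i^2\lesssim L^2/\ell$ and $\bE[b^2\mid a_i]\lesssim r_i/\ell$, and a ball of radius $g_0$ contains $O(L)$ half-edges. Therefore
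\begin{equation}\label{adm}
\bE\,\omega^2\lesssim\frac1\ell,\qquad\bE(1-\one)\lesssim\frac L\ell,\qquad\bE[\omega^2+1-\one\mid a_i]=\tO\Big(\frac{r_*}\ell\Big).
\end{equation}
In particular admissible pairs exist, and conditioning on them multiplies $\bE[\one\,\cdot\,]$ by $1+O(L/\ell)$. The lemmas below hold for each active parameter.

\begin{lemma}\label{l:K}
Let $K$ be an operator on $U$, and set $[K]=\tr(W\bu^TK\bu)$. Then
\begin{equation}\label{mean}
\bE^*[K]=\frac1\ell\sum_i\frac{\tau_{\bar i}}{\ell_i}\tr(P_iK)+\tO\Big(\frac{r_*}{\ell^2}\Big)\|K\|_1+O\Big(\frac{L^{1/2}}{\ell^{3/2}}\Big)\|K\|_2.
\end{equation}
Moreover, even conditionally on the color,
\begin{equation}\label{crude}
\bE^*[K]=\tO(\ell^{-3/2})\|K\|_1,\qquad\bE^*\big([K]^2\big)=\tO(\ell^{-2})\|K\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{W}), (\ref{adm}) and Cauchy--Schwarz,
$$\bE[\one W_{ii}\mid a_i]=\tau_{\bar i}/\ell_i+\tO(r_*/\ell),\qquad\bE(\one W_{12}-1)^2\lesssim L/\ell.$$
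By (\ref{iso}), $u_i^TKu_i$ has mean $\tr(P_iK)/\ell_i$, first absolute moment at most $\|K\|_1/\ell_i$, and second moment at most $\|K\|_2^2/\ell_i$. Also $u_i^TKu_{\bar i}$ has mean zero and second moment at most $\|K\|_2^2/\ell_i^2$. Averaging over the color gives (\ref{mean}). The first bound in (\ref{crude}) follows from $|\tau_i|\lesssim L\sqrt\ell$. The second follows from $|W_{ii}|\lesssim|d_{\bar i}|$ and independence.
\end{proof}

\begin{lemma}\label{l:row}
For every $s\in U$, we have $\displaystyle\bE^*\|s'\|^4\le\Big(1+\frac{\rho-1+1/L}\ell\Big)\|s\|^4$.
\end{lemma}

\begin{proof}
Assume that $\|s\|=1$, so $\|\alpha\|\le1$ and $\bE\alpha_i^2\lesssim1/\ell$. The $i$-th column of $\by W$ is $Su_{\bar i}+w_i$, where
$$\|w_i\|\lesssim\omega(1+\sqrt{r_{\bar i}})+|d_{\bar i}|(1+\sqrt{r_i}).$$
Separating the cases $r_{\bar i}\le2$ and $r_{\bar i}>2$, we get $\bE[\one\|w_i\|^4\mid a_i]=\tO(\xi)$ from (\ref{reg}) and (\ref{adm}). Hence $\by W\alpha=v+w$, with $v=\sum_i\alpha_iSu_{\bar i}$ and
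\begin{equation}\label{vw}
\bE\|v\|^k\lesssim1/\ell,\qquad\bE\,\one\|w\|^k=\tO(\xi^{1/2}/\ell)\qquad(k=2,4).
\end{equation}
Write $\|s'\|^2=1+Y_0+Y_1+Y_2$, where
\begin{gather*}
Y_0=\sum_i\alpha_i^2(r_{\bar i}-1),\qquad Y_1=2\ip s{v+w},\\
Y_2=2\alpha_1\alpha_2\ip{Su_1}{Su_2}+2\ip vw+\|w\|^2.
\end{gather*}

Call a quantity small if it is $\tO(\xi^{1/4}/\ell)$. We have $\bE\alpha_1^2\alpha_2^2\lesssim\ell^{-2}$, $\bE\ip{Su_1}{Su_2}^2\lesssim\xi$ and $|\ip{Su_1}{Su_2}|\le r_*$. Together with (\ref{vw}), this shows that $\bE\one|Y_2|$ and $\bE\one Y_2^2$ are small. So is $\bE\one Y_1^2$, because $\bE\ip sv^2\lesssim\|S\|^2/\ell^2$. Next,
$$Y_1=2\,[s(Ss)^T]-2\alpha^TZW\alpha.$$
The mean of the first term is small by (\ref{crude}). By (\ref{W2}), the $i$-th column of $ZW$ is $O(|d_{\bar i}|+\omega)$, so the mean of the second term is small by (\ref{adm}) and Cauchy--Schwarz.

Finally, $\bE Y_0^2\lesssim1/\ell$, and convexity gives $(1+Y_0)^2\le1+\sum_i\alpha_i^2(r_{\bar i}^2-1)$. Using (\ref{adm}) once more, we obtain
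$$\bE\,\one(\|s'\|^4-1)\le(\rho-1)\bE\|\alpha\|^2+\tO(\xi^{1/8}/\ell).$$
The average of $\bE\|\alpha\|^2$ over the color is $1/\ell$, and the claim follows.
\end{proof}

\begin{lemma}\label{l:D}
If $\max_i|\tau_i|\le\sqrt\ell$, or if $\rho\le B^{-1/2}$, then $\bE^*D'\le D+O(L^{3/2}/\ell)$.
\end{lemma}

\begin{proof}
Set $\tilde S=S+S\bu W\bu^TS$, so that $S'=P'\tilde SP'$. Then $\ip{u_a}{\tilde Su_a}=d_a+\delta_a$, where $\delta_a=\alpha_a^TW\alpha_a$ and $\alpha_a=\bu^TSu_a$. Consider first
\begin{align*}
\tilde D&=\sum_{a\ne a_1,a_2}(d_a+\delta_a)^2\\
&\le D-d_1^2-d_2^2+2\sum_ad_a\delta_a-2\sum_id_i\delta_{a_i}+\sum_a\delta_a^2.
\end{align*}
We have $\sum_ad_a\delta_a=[K]$ with $K=\sum_ad_aSu_au_a^TS$, and $\|K\|_1\lesssim L\sqrt{\rho\ell}$. Its mean is $O(L^{3/2}/\ell)$, by (\ref{mean}) under the first hypothesis and by (\ref{crude}) under the second.

For the other terms, fix the color. By (\ref{W2}), $d_i\delta_{a_i}=O(d_i^2\omega)$, which has mean $O(1/\ell)$ by (\ref{adm}). Similarly, $\bE\one d_i^2=\bE d_i^2-O(1/\ell)$. Now
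$$\delta_a=W_{11}\alpha_{a,1}^2+W_{22}\alpha_{a,2}^2+2W_{12}\alpha_{a,1}\alpha_{a,2}.$$
Here $W_{11}W_{22}$ and $W_{12}$ are bounded, and
$$\bE\sum_a\alpha_{a,1}^2\alpha_{a,2}^2\lesssim1/\ell,\qquad\sum_a\alpha_{a,i}^4\le(1+O(1/\ell))r_i^2.$$
Separating the cases $r_i\le2$ and $r_i>2$ gives $\bE\one W_{ii}^2r_i^2\le\rho\,\bE d_{\bar i}^2+O(1/\ell)$. By Cauchy--Schwarz,
$$\bE\,\one\sum_a\delta_a^2\le\rho\,\bE(d_1^2+d_2^2)+O(L/\ell).$$
Since $(\rho-1)\bE d_i^2\le O(L/\ell)$, we obtain $\bE^*\tilde D\le D+O(L^{3/2}/\ell)$.

It remains to replace $u_a$ by $u_a'$. These differ only if $a$ has type $i\in\{1,2\}$, and then $u_a'=(1-\ell_i^{-2})^{-1/2}(u_a+u_i/\ell_i)$. Hence
$$\sqrt{D'}\le(1+O(\ell^{-2}))\big(\tilde D^{1/2}+O(\|\tilde S\bu\|/\ell)\big).$$
By (\ref{W2}), $\|\tilde S\bu\|^2=\|S\bu W\|^2\lesssim\sum_ir_i(1+d_{\bar i}^2)$, which has bounded mean. Thus $\bE^*D'\le\bE^*\tilde D+O(L/\ell)$.
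\end{proof}

\begin{lemma}\label{l:early}
Assume in addition that $\ell\ge\ell_*$ and that, for all active parameters, $\Phi\le\Lambda^{2p}$, $|\tau_i|\le B^{1/10}\Lambda$ and $\sum_{r_a>2}r_a^2=\tO(\Lambda^2)$. Then, for every type $j$:
\begin{enumerate}
\item $\bE^*\Phi'\le(1+C_*/\ell)\Phi+\tO(\Lambda^{2p-4})$, where $C_*\ge1$ depends only on $h$;
\item $\bE^*(\tau_j'-\tau_j)^2=\tO(\Lambda^2/\ell)$, and
$$\bE^*\tau_j'=\Big(1-\frac1\ell\Big)\tau_j+\frac1\ell\sum_i\frac{\|P_jSP_i\|_2^2}{\ell_i}\,\tau_{\bar i}+\tO(\Lambda/\ell);$$
\item $\bE^*(Q_j'-Q_j)^2=\tO(\Lambda^4/\ell)$, and
$$\bE^*Q_j'\le\Big(1-\frac2\ell\Big)Q_j+\frac h{\ell^2}\max_iQ_i^2+\tO(B^{1/10}\Lambda^2/\ell).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\|S\|\le\Lambda$, $r_*=\tO(\Lambda)$ and $\Lambda^4\ge\ell$.

(1) Let $E=S\bu W\bu^TS$. Compression decreases Schatten norms, so $\Phi'\le\tr(S+E)^{2p}$. The term linear in $E$ is $2p\,[S^{2p+1}]$, whose mean is $o(\Phi/\ell)$ by (\ref{crude}). Expand a word with $k\ge2$ factors $E$ in an eigenbasis of $S$, and apply the weighted inequality of arithmetic and geometric means to the eigenvalues. Its trace is then bounded by
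$$\|E\|_2^{k-2}\tr(|S|^{2p-k}E^2)\le\tr(S^{2p-2}E^2)+\|E\|_2^{2p}.$$
The first term on the right is at most $4\sum_{i,j}W_{ij}^2\|S^pu_i\|^2r_j$. The summands with $i\ne j$ have mean at most an absolute constant times $h\Phi/\ell$, and those with $i=j$ have mean $\tO(r_*/\ell)\Phi/\ell$. Also $\|E\|_2\lesssim\sqrt{r_1r_2}+|d_2|r_1+|d_1|r_2$. This is always $\tO(\Lambda)$ and has bounded fourth moment, so $\bE^*\|E\|_2^{2p}=\tO(\Lambda^{2p-4})$.

(2) Lemma \ref{l:update} and the last identity in (\ref{W2}) give $\tau_j'-\tau_j=[K]$ with $K=SP_jS-P_{\bar j}$. We have $\|K\|_1\lesssim\ell$ and $\|K\|_2\lesssim\Lambda\sqrt\ell$. Apply Lemma \ref{l:K}.

(3) By Lemma \ref{l:update},
$$Q_j'=\|P_j'SP'\|_2^2+2\tr(W\by^TSP_j\by)+\|P_j\by W\by^T\|_2^2.$$
Set $R=1+r_1+r_2$. On admissible pairs, $\|Z\|=\tO(1)$ and $W-J=\tO(\|Z\|)$. Substituting $\by=S\bu-\bu Z$, we find
\begin{gather*}
Q_j'-Q_j=Y+2\,[S^2P_jS]+\tO(\|Z\|R^2),\\
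Y=\|P_jS\bu J\bu^TS\|_2^2-\|SP_j\bu\|_2^2-\|P_jS\bu\|_2^2=O(R^2).
\end{gather*}
The operator $S^2P_jS$ has trace norm $O(\Lambda\ell)$ and Hilbert--Schmidt norm $O(\Lambda^2\sqrt\ell)$. By Lemma \ref{l:K}, it contributes only to the stated error terms. Since $\bE R^4=\tO(\Lambda^4/\ell)$, the second moment bound follows.

The event $R>5$ contributes $\tO(\Lambda^2/\ell)$ to $\bE R^2$, and $\bE\|Z\|=\tO(\ell^{-1/2})$. Hence $\bE\one\|Z\|R^2$ and $\bE(1-\one)R^2$ are $\tO(\Lambda^2/\ell)$, and it suffices to average $Y$ without the admissibility condition. Averaged also over the color, each negative term of $Y$ has mean $-Q_j/\ell$. The positive term is
$$\sum_i\|P_jSu_i\|^2r_{\bar i}+2\ip{Su_1}{P_jSu_2}\ip{Su_1}{Su_2},$$
with mean at most $(Q_j/\ell)\max_i(Q_i/\ell_i)+O(\Lambda^2/\ell)$. By (\ref{bal}), replacing $\ell_i$ by $\ell/h$ costs $\tO(\ell^{-1/2})$.
\end{proof}

\subsection{}
Set $k_0=\lceil2C_*\rceil$ and $t_{\sigma,j}=t_\sigma(1-j\ep)$ for $1\le j\le2k_0+3$. For a gluing, let $G(t)=(z(t)-A)^{-1}$, extended by zero on $\CW^\perp$. Let $G(t)|_e$ be its $2\times2$ block at the ends of an edge $e$.

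\begin{definition}\label{d:good}
A gluing is \emph{good} if its girth is at least $g_0$ and, for every sign $\sigma$, the operator $z(t_{\sigma,k_0+1})-A$ has the correct inertia and
\begin{equation}\label{local}
\sum_e\big\|G(t)|_e-\bG(t)\big\|^2\le n\ep^2\qquad\text{for }t=t_{\sigma,k_0+2},\ t_{\sigma,k_0+3}.
\end{equation}
\end{definition}

\begin{proposition}\label{p:good}
The proportion of good gluings is at least $e^{-B}$.
\end{proposition}

\begin{proof}
Start from the empty gluing, at the stage $\ell^{(0)}=h(n-1)$, and take random steps down to the stage $\lceil1/\xi\rceil$. For $1\le k\le k_0$, set $\ell^{(k)}=\lceil n^{1-k/(3k_0)}\rceil$, so that $\ell^{(k_0)}=\ell_*$. The steps from $\ell^{(k-1)}$ to $\ell^{(k)}$ form the $k$-th period. In it, the active parameters are
$$t_{\sigma,j}\quad\text{and}\quad t_{\sigma,j}+\kappa,\qquad k+1\le j\le2k_0+3-k.$$
The parameters of the last period remain active below $\ell_*$. We stop as soon as (\ref{bal}) fails, or one of the following fails for an active parameter:
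\begin{enumerate}
\item[(a)] $D\le L^2$;
\item[(b)] if $\ell\ge\ell_*$, then $\Phi\le\Lambda^{2p}$ and $|\tau_i|\le B^{1/10}\Lambda$ for all $i$;
\item[(c)] if $\ell\le\ell_*$, then $\rho\le B^{-1/2}$.
\end{enumerate}

Until we stop, \S\ref{s:step} applies. Indeed, the inertia is correct by Lemma \ref{l:update}. For $\ell\ge\ell_*$, Lemma \ref{l:comp}(2) gives $r_a\le1+O(1/L)+x_a$ with $\sum_ax_a^2=\tO(\Lambda^2)$. Since $\Lambda^2\le B^{-9/5}\ell$, this yields (\ref{reg}) and the hypotheses of Lemmas \ref{l:D} and \ref{l:early}. For $\ell\le\ell_*$, (\ref{reg}) follows from (a), (c) and $\|S\|_2^2\le2\ell\sqrt\rho$.

\smallskip
\emph{It is likely that we never stop.} The colors are drawn without replacement, so (\ref{bal}) is likely to hold throughout, by Hoeffding's inequality. For the other conditions we use the maximal inequality for supermartingales, in the following form. If $Y\ge0$ starts at $Y_0$ and $\bE^*Y'\le(1+c_\ell)Y+b_\ell$ until we stop, with deterministic $b_\ell,c_\ell\ge0$, then $Y$ exceeds $y$ with probability at most $y^{-1}(Y_0+\sum b_\ell)\prod(1+c_\ell)$.

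By (\ref{init}) and Lemma \ref{l:D}, (a) fails with probability $O(L^{-1/2}\log n)$.

At the beginning of a period, every parameter that is active in it has, on both sides and at distance $\gtrsim\ep$, parameters with the correct inertia. Lemma \ref{l:comp}(1) gives $\|S\|\lesssim1/\ep$, and so $\Phi\lesssim\Lambda^{2p}/n$. By Lemma \ref{l:early}(1), $\Phi$ exceeds $\Lambda^{2p}$ during the period with probability $\tO(n^{1/6}(n^{-1}+n\Lambda^{-4}))=o(1)$.

By Lemma \ref{l:early}(2), the vector $\tau$ evolves as $\tau'=\mathsf M\tau+\tO(\Lambda/\ell)+(\mathsf m'-\mathsf m)$, where $\mathsf m$ is a martingale starting at $0$. By Doob's inequality, it is likely that $\mathsf m=\tO(\Lambda)$ throughout. The matrix $\mathsf M=I+O(1/\ell)$ has nonnegative entries, and its column sums are at most $1+(\sqrt\rho-1)/\ell\le1+O(1/(L\ell))$. Therefore products of these matrices are bounded. Since $\tau'-\mathsf m'=\mathsf M(\tau-\mathsf m)+\tO(\Lambda/\ell)$, we get $\tau=\tO(\Lambda)$. So (b) is unlikely to fail.

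Set $b_0=n^{2/3}B^{-3/2}$. By Lemma \ref{l:early}(3), it is likely that the martingale parts $\mathsf m_j$ of the $hQ_j$ stay below $b_0$ in absolute value for $\ell\ge\ell_*$. Then $y=b_0+\max_j(hQ_j-\mathsf m_j)$ dominates every $hQ_j$ and satisfies
$$y'\le(1-2/\ell)y+y^2/\ell^2+O(b_0/\ell).$$
We claim that $y\le\ell^2/(\ell+C_\ell)$, where $C_\ell=n\ep\log\ell/(4\log n)$. This holds initially by (\ref{init}). For fixed $C$, the function $f(\ell)=\ell^2/(\ell+C)$ is convex, and so
$$f(\ell-1)\ge f(\ell)-\frac{df}{d\ell}=(1-2/\ell)f(\ell)+f(\ell)^2/\ell^2.$$
Passing from $C_\ell$ to $C_{\ell-1}$ increases $f(\ell-1)$ by $\gtrsim n^{2/3}/(B\ell\log n)$, which absorbs $O(b_0/\ell)$. The claim follows by induction. At the stage $\ell_*$ it gives $Q_j/\ell_j\lesssim1/B$, and hence
$$\rho\le2\max_jQ_j/\ell_j+\tO(\Lambda^2/\ell_*)\lesssim1/B.$$

For every $a$ that is free at the stage $\ell_*$, take the vector $SPe_a$ of that stage and transport it through the later steps; call the result $s_a$. Set $\Psi=\ell^{-1}\sum_a\|s_a\|^4$. By Lemma \ref{l:update}, at any later stage $SPe_a$ equals $s_a$ minus the average of the $s_{a'}$ over the free $a'$ of the same type. Hence $\rho\lesssim\Psi$. Now $\Psi\lesssim1/B$ at the stage $\ell_*$, and Lemma \ref{l:row} with (c) gives $\bE^*\Psi'\le(1+O(1/(L\ell)))\Psi$. So (c) is unlikely to fail.

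\smallskip
\emph{Completion.} If we have not stopped, then $\|S\|\le1/2$ at the last stage. By Lemma \ref{l:update}(2), every completion has the correct inertia at the active parameters. Choose a completion with the largest girth and, subject to this, with the fewest shortest cycles. Suppose that its girth is less than $g_0$. Then a shortest cycle contains an edge added in the completion. There are $\gtrsim1/\xi$ added edges of its color, so one of them is at distance at least $g_0$ from it. By Lemma \ref{l:girth}, switching the two improves the completion, a contradiction.

\smallskip
\emph{Proof of (\ref{local}).} Fix $s\in\CV$ with $\|s\|=O(1)$, and let $s_\ell$ be its transport to the stage $\ell$, set to zero once we stop. Lemma \ref{l:row} shows that $\|s_\ell\|^4$ has expectation $O(\min(1,\ell/\ell_*))$. By (\ref{gauss}), $\ip s{(M-S_0)^{-1}s}$ is the sum of the terms $[s_\ell s_\ell^T]$ and of a last term bounded by $2\|s_{\lceil1/\xi\rceil}\|^2$. Split the sum into conditional means and martingale differences. By (\ref{crude}), both parts have $L^2$ norm $\tO(\ell_*^{-1/2})$. The last term has $L^2$ norm $O((\xi\ell_*)^{-1/2})$. By polarization, on the event that we do not stop,
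\begin{equation}\label{isot}
\ip s{(M-S_0)^{-1}\tilde s}\ \text{ has $L^2$ norm }o(\ep),
\end{equation}
uniformly over deterministic $s,\tilde s\in\CV$ of bounded norm.

Put $\hat S=\bar\zeta(NN^T-I)$ and $\Sigma=(M-\hat S)^{-1}=\chi(M-S_0)^{-1}\chi$. Apply (\ref{wood}) to $z-A=g^{-1}-N^T(M-\zeta)N$. On $\CV$, this gives
\begin{align*}
NGN^T&=gNN^T\big(I+\Sigma(\hat S+\bar\zeta)\big)=gNN^T\Sigma(M+\bar\zeta),\\
NGN^TM&=gNN^T\big(\zeta+\Sigma(I+\hat S\zeta)\big),
\end{align*}
where the second line uses $\bar\zeta M=M\zeta$. Let a half-edge go from $x\in V_\nu$ to a neighbor $y$, and evaluate both quadratic forms at its projection to $\CV$. By (\ref{isot}), the differences $G_{xx}-g_\nu$ and $G_{xy}-t/(1-t)$ have $L^2$ norm $o(\ep)$. By Markov's inequality, (\ref{local}) is likely.

\smallskip
Thus the process is likely to produce a good gluing. Without the admissibility condition, and with a uniform completion, it would produce a uniform gluing. By (\ref{adm}), our process therefore produces any given gluing with probability at most $(n!)^{-h}\exp(O((L+1/\xi)\log n))$. The proposition follows.
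\end{proof}

\section{Switchings and Ramanujan bigraphs}

\subsection{}
Fix a good gluing, with graph $X$, and an orthonormal eigenbasis $\{\phi\}$ of $A$ on $\CW$, with eigenvalues $\lambda_\phi$. For a sign $\sigma$, let $\CI_\sigma\subset\CN_\sigma$ be spanned by the $\phi$ with
$$|\lambda_\phi-z_\sigma|\le\eta\log n,\qquad\text{respectively}\qquad|\lambda_\phi-z_\sigma|\le B^{40}\eta.$$
Let $\Pi$ be the projection onto $\CN_\sigma$, and let $F$ be the inverse of $z_\sigma-A$ on $\CW\ominus\CN_\sigma$, extended by zero. Set
$$\mu(x)=\sum_\phi\frac{\phi(x)^2}{(\eta+|\lambda_\phi-z_\sigma|)^2}.$$
We suppress $\sigma$ from $\Pi,F,\mu$. From now on, $t,\zeta_\nu,\bG$ without further indication are taken at $t_\sigma$.

Let $t',t''$ be the two parameters in (\ref{local}). By the inertia condition in Definition \ref{d:good}, $z(t')-\lambda_\phi$ and $z(t'')-\lambda_\phi$ have the same sign and are of size $\asymp\eta+|\lambda_\phi-z_\sigma|$. Thus $\eta\mu(x)\asymp|G(t')_{xx}-G(t'')_{xx}|$, and (\ref{local}) gives
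\begin{equation}\label{mu}
\sum_x\mu(x)^2\lesssim n\ep^{-2}.
\end{equation}
The spectral decomposition also gives
\begin{equation}\label{F}
\begin{gathered}
\|\Pi e_x\|^2\lesssim B^{80}\eta^2\mu(x),\qquad\|Fe_x\|^2\lesssim\mu(x),\\
\|F\|\le B^{-40}\eta^{-1},\qquad\|F\|_2^2\lesssim n/\ep,
\end{gathered}
\end{equation}
as well as $|F_{xy}-G(t')_{xy}|\lesssim B^{80}\eta\sqrt{\mu(x)\mu(y)}$. Therefore
\begin{equation}\label{Floc}
\sum_e\big\|F|_e-\bG\big\|^2\lesssim B^{160}n\ep^2.
\end{equation}

A \emph{sample} consists of $m$ independent ordered pairs of edges $(x_jy_j,x_j'y_j')$, the two edges of a pair having the same color. The pairs have a common law, with density at most $2$ relative to the uniform one. Let $\Xi_j$ be the matrix with columns $e_{x_j}-e_{x_j'}$ and $e_{y_j}-e_{y_j'}$, which lie in $\CW$, and let $\Xi=(\Xi_1,\dots,\Xi_m)$. Switching the $j$-th pair subtracts $\Xi_jJ\Xi_j^T$ from $A$.

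\begin{lemma}\label{l:sample}
Let $B^{200}\le m\lesssim B^8n\eta$. Then $\bE\|\Pi\Xi_j\|_2^4\lesssim B^{166}n^{-2}$, and it is likely that the following hold for every sign.
\begin{enumerate}
\item The $2m$ edges are at mutual distance at least $g_0$.
\item $\sum_j\|\Pi\Xi_j\|_2^4\le B^{167}mn^{-2}$ and $\|\Pi\Xi\|^2\lesssim m/n$.
\item $\eta^2\|F\Xi\|^2\le B^{-38}m/n$.
\item After discarding at most $2B^{38}$ pairs, the matrix $\Xi^TF\Xi$ differs from the block diagonal matrix $\bigoplus_j2\bG$ by $O(B^{-9})$ in norm. If $m=\lceil B^{200}\rceil$, no pair is discarded.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) fails with probability $O(m^2L/n)$. The moment bound follows from (\ref{mu}) and (\ref{F}). Note that $\|\bE\,\Xi_j\Xi_j^T\|\lesssim1/n$. So (2) follows from Markov's inequality, and from Chebyshev's inequality for $\sum_j\Pi\Xi_j\Xi_j^T\Pi$ in the Hilbert--Schmidt norm. Similarly,
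\begin{equation}\label{R}
\bE\Big\|\sum_jF\Xi_j\Xi_j^TF\Big\|_2^2\lesssim\frac{m^2}{n^2}\|F\|^2\|F\|_2^2+\frac m{\ep^2}\lesssim B^{-77}\frac{m^2}{n^2\eta^4},
\end{equation}
which gives (3).

For (4), the diagonal blocks cause no difficulty, since (\ref{F}) and (\ref{Floc}) give
$$\bE\sum_j\|\Xi_j^TF\Xi_j-2\bG\|^2\lesssim m\big(B^{160}\ep^2+(n\ep)^{-1}\big)\le B^{-100}.$$
Let $\CO$ be $\Xi^TF\Xi$ with the diagonal blocks replaced by zero. Then
$$\bE\|\CO\|_2^2\lesssim m^2/(n\ep)\lesssim B^{19}.$$
If $m=\lceil B^{200}\rceil$, the middle term is at most $B^{-100}$, and we are done. In general, for $j\ne k$,
$$(\CO^2)_{jk}=\Xi_j^T\Big(\sum_{l\ne j,k}F\Xi_l\Xi_l^TF\Big)\Xi_k.$$
By independence and (\ref{R}), $\bE\sum_{j\ne k}\|(\CO^2)_{jk}\|_2^2\lesssim B^{-77}(m/(n\eta))^4\lesssim B^{-45}$. So it is likely that $\|\CO\|_2^2\le B^{20}$ and that the off-diagonal part of $\CO^2$ has norm at most $B^{-18}$. Discard every $j$ with $\tr(\CO^2)_{jj}>B^{-18}$; there are at most $B^{38}$ of them for each sign. The remaining principal submatrix of $\CO^2$ has norm at most $2B^{-18}$, and hence that of $\CO$ has norm $O(B^{-9})$.
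\end{proof}

\subsection{}
For $\psi\in\CN_\sigma$, define two functions on the edges by
$$(\sfa\psi)(xy)=\psi(x)-\zeta_2\psi(y),\qquad(\sfb\psi)(xy)=\psi(y)-\zeta_1\psi(x).$$
They have sum zero on every color. Extend $\sfa,\sfb$ linearly to $\CN=\bigoplus_\sigma\CN_\sigma$, and set $\CI=\bigoplus_\sigma\CI_\sigma$. Let $\boldsymbol\sigma$ be the operator on $\CI$ that equals $\sigma$ on $\CI_\sigma$.

Orthonormal eigenfunctions with positive eigenvalues have orthogonal restrictions to each $V_\nu$, of squared norm $1/2$. Hence $\sfa^T\sfa$, $\sfb^T\sfb$ and $\sfa^T\sfb$ are diagonal in the basis $\{\phi\}$. The edge functions $\phi(x)$ and $\phi(y)$ have Gram matrix $\frac12\left(\begin{smallmatrix}q_1+1&\lambda_\phi\\\lambda_\phi&q_2+1\end{smallmatrix}\right)$. This is uniformly positive definite, since $z_\sigma^2<(q_1+1)(q_2+1)$. Also $(q_1+1)\zeta_1+(q_2+1)\zeta_2=(1+t)z_\sigma$ by (\ref{crit}). Thus, for $\phi\in\CN_\sigma$,
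\begin{equation}\label{ab}
\|\sfa\phi\|\asymp1,\qquad\|\sfb\phi\|\asymp1,\qquad\ip{\sfa\phi}{\sfb\phi}=\tfrac12(1+t)(\lambda_\phi-z_\sigma).
\end{equation}

In case (II), we need such relations one color at a time. For a color $c$, let $\sfa_c,\sfb_c$ be the maps on $\CI$ obtained by restricting $\sfa\psi,\sfb\psi$ to the edges of color $c$. Call a good gluing \emph{equidistributed} if $\|\sfa_c^T\sfb_c\|\le1/B$ for all $c$.

Given a sample, define linear forms and a bilinear form on $\CN$ by
\begin{gather*}
\alpha_j(\psi)=(\sfa\psi)(x_jy_j)-(\sfa\psi)(x_j'y_j'),\qquad\beta_j(\psi)=(\sfb\psi)(x_jy_j)-(\sfb\psi)(x_j'y_j'),\\
Y_j(\psi,\tilde\psi)=\alpha_j(\psi)\beta_j(\tilde\psi).
\end{gather*}
We have $\|Y_j\|_2\lesssim\sum_\sigma\|\Pi\Xi_j\|_2^2$. The next proof rests on the fact that switching the $j$-th pair changes the sign of $Y_j$, up to a small error.

\begin{proposition}\label{p:equi}
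There exists an equidistributed good gluing.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of good gluings that are not equidistributed. Take a uniform sample of size $m=\lceil B^{200}\rceil$. We specify its edges by their half-edges on the side $1$, so that the same sample makes sense for every gluing. The sum $\sum_{j\in c}Y_j$ over the pairs of color $c$, restricted to $\CI$, has mean $\frac{2m}{hn}\sfa_c^T\sfb_c$. Its standard deviation in the Hilbert--Schmidt norm is $O(B^{83}\sqrt m/n)=O(B^{-17}m/n)$. Hence, for $X\in\mathcal B$, it is likely that the conclusions of Lemma \ref{l:sample} hold and that
\begin{equation}\label{biased}
\Big\|\sum_{j\in c}Y_j\big|_\CI\Big\|\ge\frac m{hnB}\qquad\text{for some }c.
\end{equation}
In that case, we say that the sample \emph{detects} $X$.

Now fix a sample with distinct half-edges. The $m$ switchings generate a free action of $(\mathbb Z/2)^m$ on the gluings. Suppose that the sample detects $X\in\mathcal B$, and also the gluing $X'\in\mathcal B$ obtained from $X$ by switching the pairs in a set $\mathcal J$. Let $\epsilon_j=-1$ for $j\in\mathcal J$ and $\epsilon_j=1$ otherwise. Primes on $A,\CI,\alpha_j,\beta_j$ will refer to $X'$.

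Take $\psi'\in\CI_\sigma'$ with $\|\psi'\|\le1$. Set $\psi=\Pi\psi'\in\CN_\sigma$ and $w=(z_\sigma-A')\psi'$, so that $\|w\|\le\eta\log n$. Then
$$\psi'=\psi+Fw-F\sum_{j\in\mathcal J}\Xi_jJ\Xi_j^T\psi'.$$
Apply $\Xi^T$ and use Lemma \ref{l:sample}(2)--(4). Since $\det(I+2\bG J)=1$, we get $\|\Xi^T\psi'\|\lesssim\sqrt{m/n}$. Moreover, up to an error of norm $O(B^{-9}\sqrt{m/n})$ in $\bR^{2m}$,
$$\Xi_j^T\psi=\Xi_j^T\psi'\quad(j\notin\mathcal J),\qquad\Xi_j^T\psi=(I+2\bG J)\,\Xi_j^T\psi'\quad(j\in\mathcal J).$$
A direct computation gives
$$(1,\,-\zeta_2)(I+2\bG J)=(1,\,\zeta_2),\qquad(-\zeta_1,\,1)(I+2\bG J)=(\zeta_1,\,1).$$
In $X'$, the vertices $y_j$ and $y_j'$ have exchanged roles for $j\in\mathcal J$. So, with the same error, $\alpha_j'(\psi')=\alpha_j(\psi)$ and $\beta_j'(\psi')=\epsilon_j\beta_j(\psi)$ for all $j$. Consequently, (\ref{biased}) for $X'$ implies
$$\Big\|\sum_{j\in c}\epsilon_jY_j\Big\|_2\ge\frac m{2hnB}\qquad\text{for some }c,$$
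where the $Y_j$ belong to $X$. By Lemma \ref{l:sample}(2), the square of the right side is $\gtrsim B^{31}\sum_j\|Y_j\|_2^2$. For uniform signs $\epsilon_j$, this requires one of $O(n^2)$ matrix entries to exceed its standard deviation by a factor $\gtrsim B^{31/2}$. By Hoeffding's inequality, the proportion of such sets $\mathcal J$ is at most $\exp(-B^{30})$.

Thus a sample detects at most this proportion of every orbit. Averaging over the samples, $\mathcal B$ contains a proportion at most $2\exp(-B^{30})$ of all gluings. Compare with Proposition \ref{p:good}.
\end{proof}

For a bigraph, let $T_\nu$ be Hashimoto's operator on edge functions: $(T_\nu f)(e)$ is the sum of $f$ over the other edges through the $V_\nu$-end of $e$. It is symmetric, with eigenvalues among $q_\nu$ and $-1$.

\begin{lemma}\label{l:gram}
For an equidistributed good gluing and every color $c$, we have $\sfa_c^T\sfa_c=h^{-1}\sfa^T\sfa+o(1)$ and $\sfb_c^T\sfb_c=h^{-1}\sfb^T\sfb+o(1)$ in norm on $\CI$.
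\end{lemma}

\begin{proof}
Only case (II) needs a proof. Write $\sfA_c=\sfa_c^T\sfa_c$ and $\sfB_c=\sfb_c^T\sfb_c$. On $\CI_\sigma$ we have $A=z_\sigma+o(1)$, and (\ref{tree}) gives $\sfa=\zeta_2T_1\sfb+o(1)$ and $\sfb=\zeta_1T_2\sfa+o(1)$.

Fix a vertex on the side $1$ of $X_0$. For each color $c$ at this vertex, identify the edges of color $c$ with the fiber, and let $\mathsf s$ be the sum of the $\sfb_c$ over these colors. Then $\sfa_c=q_2^{-1/2}(\mathsf s-\sfb_c)\boldsymbol\sigma+o(1)$. Equidistribution gives $\mathsf s^T\sfb_c=\sfB_c+o(1)$, and hence $\mathsf s^T\mathsf s=\sum_c\sfB_c+o(1)$. We expand $\sfa_c^T\sfa_c$, argue in the same way on the side $2$, and obtain
$$\sfA_c=q_2^{-1}\boldsymbol\sigma(T_1\sfB)_c\,\boldsymbol\sigma+o(1),\qquad\sfB_c=q_1^{-1}(T_2\sfA)_c+o(1).$$
Here $T_1,T_2$ are the operators of $X_0$, acting on the index $c$. So, for unit vectors $\psi\in\CI_\sigma$ and $\tilde\psi\in\CI_{\tilde\sigma}$, the function $f(c)=\ip\psi{\sfA_c\tilde\psi}$ is within $o(1)$ of a solution of the fixed linear system
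$$f=\sigma\tilde\sigma\,(T_1/q_1)(T_2/q_2)f.$$

Both factors are contractions, and $T_1/q_1$ preserves the norm of its fixed vectors only. Hence a solution satisfies $T_1f=q_1f$ and $T_2f=\sigma\tilde\sigma q_2f$. If $\sigma=\tilde\sigma$, then $f$ is constant, because $X_0$ is connected. If $\sigma\ne\tilde\sigma$ and $f\ne0$, then $q_2=1$, and the sign of $f$ is a proper two-coloring of the regular graph that $X_0$ subdivides. That is the exceptional situation, in which there is only one sign. Therefore $\sfA_c$, and then $\sfB_c$, is independent of $c$ up to $o(1)$. Summing over $c$ identifies the common values.
\end{proof}

\subsection{}
We can now remove the remaining error.

\begin{proof}[Proof of Theorems \ref{t:exist} and \ref{t:cover}]
Start with an equidistributed good gluing. Define a symmetric operator on edge functions, block diagonal with respect to the colors, by
$$K=\bigoplus_c\big(\sfa_c\boldsymbol\sigma\sfb_c^T+\sfb_c\boldsymbol\sigma\sfa_c^T\big).$$
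It has norm $O(1)$. By equidistribution, Lemma \ref{l:gram} and (\ref{ab}), we have $\sigma\ip{\sfa\psi}{K\sfb\psi}\gtrsim\|\psi\|^2$ on $\CI_\sigma$. Write $\psi\in\CN_\sigma$ as $\psi_0+\psi_1$, with $\psi_0\in\CI_\sigma$ and $\psi_1\perp\CI_\sigma$. Absorbing the cross terms, we find constants $c_0,C_0>0$ such that
\begin{equation}\label{push}
\sigma\ip{\sfa\psi}{K\sfb\psi}\ge c_0\|\psi_0\|^2-C_0\|\psi_1\|^2.
\end{equation}

Next we truncate $K$. For an edge $e$ of color $c$, let $w(e)$ be the sum of the squared lengths of the rows of $\sfa_c$ and $\sfb_c$ at $e$. Then $w(xy)\lesssim(\eta\log n)^2\sum_\sigma(\mu(x)+\mu(y))$, and (\ref{mu}) gives $\sum_ew(e)^2\lesssim B^6n^{-1}\log^4n$. So the edges with $w(e)>B^7/n$ have total weight $o(1)$. Replace their rows in $\sfa_c$ and $\sfb_c$ by zero, and then subtract from each column its mean. This changes $\sfa_c$ and $\sfb_c$ by $o(1)$ in norm. The resulting operator $\tilde K$ is symmetric, has row sums zero and entries $O(B^7/n)$, and satisfies $\|\tilde K-K\|=o(1)$.

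Take a sample of size $m=\lceil C_1B^8n\eta\rceil$, where $C_1$ is a large constant, with density $1-B^{-8}n\tilde K(e,e')$ on the pairs $(e,e')$ of the same color. For $\psi\in\CN_\sigma$,
$$\bE\,Y_j(\psi,\psi)=\frac2{hn}\Big(\ip{\sfa\psi}{\sfb\psi}+B^{-8}\ip{\sfa\psi}{\tilde K\sfb\psi}\Big).$$
By (\ref{ab}), the first inner product is $O(B^{40}\eta)\|\psi\|^2$. By Chebyshev's inequality, we may fix a sample that satisfies Lemma \ref{l:sample} and for which $\sum_jY_j$ is within $B^{84}\sqrt m/n=o(\eta)$ of its mean. Discard pairs as in Lemma \ref{l:sample}(4). By part (2) of that lemma and Cauchy--Schwarz, this changes $\sum_jY_j$ by $O(B^{103}\sqrt m/n)=o(\eta)$. So the remaining pairs satisfy, uniformly for $\psi\in\CN_\sigma$,
\begin{equation}\label{gain}
\sum_jY_j(\psi,\psi)=\frac{2C_1\eta}h\ip{\sfa\psi}{K\sfb\psi}+o(\eta)\|\psi\|^2.
\end{equation}

Switch all the remaining pairs. The new gluing has girth at least $g_0$, by Lemma \ref{l:girth}. Its adjacency operator satisfies $z_\sigma-A'=z_\sigma-A+\Xi\mathbf J\Xi^T$, where $\mathbf J=\bigoplus_jJ$. We have $\det(J+2\bG)=-1$, and
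$$\delta^T(J+2\bG)^{-1}\delta=\frac2{1-t}(\delta_1-\zeta_2\delta_2)(\delta_2-\zeta_1\delta_1),\qquad\delta\in\bR^2.$$
By Lemma \ref{l:sample}(4), the matrix $\mathbf J+\Xi^TF\Xi$ has the inertia of $\mathbf J$, and its inverse is $\bigoplus_j(J+2\bG)^{-1}+O(B^{-9})$. Compute the inertia of
$$\begin{pmatrix}z_\sigma-A&\Xi\\\Xi^T&-\mathbf J\end{pmatrix}$$
in two ways: by eliminating the lower block, and by eliminating first $\CW\ominus\CN_\sigma$ and then the lower block. This gives
\begin{equation}\label{final}
\In(z_\sigma-A')=\In\big((z_\sigma-A)|_{\CW\ominus\CN_\sigma}\big)+\In(E_\sigma),
\end{equation}
where $E_\sigma=z_\sigma-A+\Pi\Xi(\mathbf J+\Xi^TF\Xi)^{-1}\Xi^T\Pi$ on $\CN_\sigma$. Since $B^{-9}\|\Pi\Xi\|^2=o(\eta)$, (\ref{gain}) yields
$$\sigma\ip\psi{E_\sigma\psi}=\sigma\ip\psi{(z_\sigma-A)\psi}+\frac{4C_1\eta}{h(1-t)}\,\sigma\ip{\sfa\psi}{K\sfb\psi}+o(\eta)\|\psi\|^2.$$
As the original gluing is good, the first term on the right is at least
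$$-O(\eta)\|\psi_0\|^2+\eta\log n\,\|\psi_1\|^2,$$
with a constant that does not depend on $C_1$. By (\ref{push}), $\sigma E_\sigma$ is positive definite if $C_1$, and then $n$, is large enough.

Now compare with $z(t_{\sigma,k_0+1})-A$, which has the correct inertia. It is definite of sign $\sigma$ on $\CN_\sigma$, and it has the same inertia as $z_\sigma-A$ on $\CW\ominus\CN_\sigma$. By (\ref{final}), $z_\sigma-A'$ has the correct inertia for every sign. By \S\ref{s:setup}, this proves (\ref{ram}). The graph is connected, because $\sqrt{q_1}+\sqrt{q_2}<\sqrt{(q_1+1)(q_2+1)}$ makes its largest eigenvalue simple. Its girth is at least $g_0\ge\frac\gamma2\log_{q_1+1}n$, and in particular it is a simple graph.
\end{proof}

\subsection{}
We end with two consequences of Theorem \ref{t:cover}.

\begin{corollary}\label{c:reg}
Let $Y_0$ be a finite connected $d$-regular graph, $d\ge3$. For every sufficiently large $n$, it has a connected $n$-fold covering of girth at least $\frac c2\log_dn$ whose new eigenvalues lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$.
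\end{corollary}

\begin{proof}
Apply Theorem \ref{t:cover} to the subdivision of $Y_0$, with $(q_1,q_2)=(d-1,1)$. The result is the subdivision of a covering of $Y_0$, whose new eigenvalues are the numbers $\lambda^2-d$.
\end{proof}

Let $G$ now denote the quasisplit group $SU(3)$ attached to an unramified quadratic extension of a $p$-adic field, and let $\tilde X$ be its Bruhat--Tits tree.

\begin{corollary}\label{c:su3}
Let $\Gamma_0\subset G$ be a torsion-free discrete co-compact subgroup. For every sufficiently large $n$, there is a subgroup $\Gamma_1\subset\Gamma_0$ of index $n$ such that every irreducible representation with Iwahori fixed vectors in $L^2(G/\Gamma_1)\ominus L^2(G/\Gamma_0)$ is tempered.
\end{corollary}

\begin{proof}
The group $\Gamma_0$ acts freely on $\tilde X$, so the covering of $X_0=\tilde X/\Gamma_0$ given by Theorem \ref{t:cover} has the form $X=\tilde X/\Gamma_1$. The Iwahori fixed vectors in $L^2(G/\Gamma_1)$ are the edge functions of $X$, on which the Iwahori--Hecke algebra acts through $T_1,T_2$. By Casselman's criterion (see \cite[\S3]{BC}), an irreducible representation with such vectors is tempered if the eigenvalues of $T_1T_2$ on them have absolute value at most $\sqrt{q_1q_2}$. By \cite{H},
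\begin{multline*}
\det(1-uT_1T_2)=(1-u)^{|E(X)|-|V(X)|}(1+q_2u)^{n_2-n_1}\\
\times\prod_{j=1}^{n_1}\big(1-(\lambda_j^2-q_1-q_2)u+q_1q_2u^2\big).
\end{multline*}
Divide by the same formula for $X_0$. By (\ref{ram}), every new eigenvalue of $T_1T_2$ equals $1$ or $-q_2$, or has absolute value $\sqrt{q_1q_2}$.
\end{proof}

\begin{thebibliography}{EFMP}

\bibitem[BC]{BC} C. Ballantine, D. Ciubotaru, \emph{Ramanujan bigraphs associated with $SU(3)$ over a $p$-adic field}, Proc. Amer. Math. Soc. 139 (2011); arXiv:1005.3504.

\bibitem[BFG]{BFG} C. Ballantine, B. Feigon, R. Ganapathy, J. Kool, K. Maurischat, A. Wooding, \emph{Explicit construction of Ramanujan bigraphs}, arXiv:1502.02739.

\bibitem[BHY]{BHY} R. Bauerschmidt, J. Huang, H.-T. Yau, \emph{Local Kesten--McKay law for random regular graphs}, Comm. Math. Phys. 369 (2019).

\bibitem[Be]{Be} J. Beiruty, \emph{Counterexamples to the Bilu--Linial signing conjecture in every degree $d\ge3$ and an improved upper bound}, arXiv:2611.37383.

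\bibitem[BL]{BL} Y. Bilu, N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006), 495--519.

\bibitem[BoC]{BoC} C. Bordenave, B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).

\bibitem[BDH]{BDH} G. Brito, I. Dumitriu, K. D. Harris, \emph{Spectral gap in random bipartite biregular graphs and applications}, Combin. Probab. Comput. 31 (2022).

\bibitem[ES]{ES} P. Erd\H os, H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg 12 (1963).

\bibitem[EFMP]{EFMP} S. Evra, B. Feigon, K. Maurischat, O. Parzanchevski, \emph{Ramanujan bigraphs}, arXiv:2312.06507.

\bibitem[HPS]{HPS} C. Hall, D. Puder, W. Sawin, \emph{Ramanujan coverings of graphs}, Adv. Math. 323 (2018).

\bibitem[H]{H} K. Hashimoto, \emph{Zeta functions of finite graphs and representations of $p$-adic groups}, Adv. Stud. Pure Math. 15 (1989).

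\bibitem[HMY]{HMY} J. Huang, T. McKenzie, H.-T. Yau, \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263.

\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips, P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988), 261--277.

\bibitem[MSS]{MSS} A. Marcus, D. Spielman, N. Srivastava, \emph{Interlacing families I: Bipartite Ramanujan graphs of all degrees}, Ann. of Math. 182 (2015), 307--325.

\bibitem[OAI]{OAI} OpenAI, \emph{Deterministic nonbipartite Ramanujan graphs in every fixed degree}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem[X]{X} Z. Xu, \emph{A 3-regular counterexample to the Bilu--Linial signing conjecture}, arXiv:2609.15591.

\end{thebibliography}

\end{document}
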